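# Keel's semiampleness conjecture for moduli spaces of curves is false

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Keel proved that the ψ-classes on $\overline M_{g,n}$ are semiample in positive characteristic, although in general they are not semiample in characteristic zero [Ke1]. He then made the following conjecture [Ke2, Conjecture 0.6].

> In positive characteristic, every nef line bundle on $\overline M_{g,n}$ is semiample.

**Previous results.** Choi [Ch2] proved that further families of nef divisors are semiample in positive characteristic, and restated the conjecture. He also found large families of nef, non-semiample divisors in characteristic zero, for $g=2,\ n\ge2$ and for $g\ge3,\ n\ge1$. To my knowledge, no nef non-semiample divisor was known on $\overline M_{0,n}$, $\overline M_{1,n}$ or $\overline M_g$ in any characteristic; see [Ch2, Question 12.1] and [Fe, Question 1.0.2].

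The space $\overline M_{0,n}$ is not a Mori dream space for $n\ge7$, by work beginning with Castravet–Tevelev [CT2] and completed by Braun [Br]. Those results concern Cox rings and effective cones. The nef cone is predicted to be polyhedral by the F-conjecture [GKM, 0.2]. This is known for $\overline M_{0,n}$ with $n\le8$ and, in characteristic $\ne2$, for $\overline M_g$ with $g\le44$ [FM].

**Theorem 1.** *For every prime $p$ there is an integer $n_0$ with the following property. Let $k$ be algebraically closed of characteristic $p$, and let $g+n\ge n_0$. If $p=2$, assume $g=0$. Then, over $k$:*

1. *$\overline M_{g,n}$ carries a nef line bundle that is not semiample.*
2. *The nef cone and the Mori cone of $\overline M_{g,n}$ are not polyhedral.*
3. *Some rational combination of the classes $\lambda,\psi_i$ and the boundary classes is not nef, although it is ample in characteristic zero.*

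Thus Keel's conjecture fails in every positive characteristic. In odd characteristic, $\overline M_g$ is not a Mori dream space for large $g$. The F-conjecture also fails in every positive characteristic; Proposition 3.2 gives a short direct proof of this. The corresponding questions in characteristic zero are not settled here, and $n_0$ is very large.

**Method.** We use the key idea of Choi's paper on Virasoro conformal blocks [Ch1, §§3.2, 5.2], which has antecedents in [GKM, Fe]. One takes a system of divisors closed under factorization, and proves nefness by proving effectivity on every factor of every boundary stratum.

We construct a system in which effectivity can fail only on the fibres of one type of an auxiliary contraction. On those fibres the divisor is governed by a prescribed divisor on a blow-up of projective space. This lets us transplant Totaro's nef non-semiample bundle over $\overline{\mathbb F}_p$ [To] into $\overline M_{0,n}$.

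The set function we use is modelled on the expander matroids of Balcan–Harvey [BH]. The contraction is a hypergraph morphism as in [CT1]. The passage to higher genus builds on a construction of Fedorchuk–Mellit [FM].

Divisors have rational coefficients unless stated otherwise. A class on an integral variety is *effective* if some positive multiple has a nonzero section.

## 2. Factorization and the induction principle

For a finite set $J$, put $M_J=\overline M_{0,J\cup\{\infty\}}$. Its interior parametrizes injective functions $x:J\to k$ modulo $x\mapsto\alpha x+\beta$. An *interior curve* is an irreducible curve meeting the interior.

For $I\subsetneq J$ with $|I|\ge2$, let $\Delta_I$ be the corresponding boundary divisor. Put $\Delta_{\{i\}}=-\psi_i$ and $\Delta_J=-\psi_\infty$. For a function $f$ on subsets of $J$ with $f(\emptyset)=0$, set
$$D(f)=-\sum_{\emptyset\ne I\subset J}f(I)\Delta_I .$$
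Call $f$ *quadratic* if it is a linear combination of the functions $I\mapsto\mathbf 1[T\subset I]$ with $|T|\in\{1,2\}$.

A *tuple* $\mathbf U=(U_1,\dots,U_j)$ consists of disjoint nonempty subsets of $J$, called its *parts*. We write $U=\bigcup U_i$ and $M_{\mathbf U}=M_{\{1,\dots,j\}}$. Restricting $f$ to unions of parts defines a divisor $D_{\mathbf U}(f)$ on $M_{\mathbf U}$.

We use the following standard facts, valid in every characteristic (see [Fe, FM, Ka]).

* **(F1)** Every divisor class has the form $D(f)$, and $D(f)=0$ if $f$ is quadratic.
* **(F2)** Every closed stratum is a product of spaces $M_{\mathbf U}$, and $D(f)$ restricts to the sum of the pullbacks of the $D_{\mathbf U}(f)$. Every tuple with at least two parts occurs. If $f(I)$ depends only on $I\cap T$, then $D(f)$ is the pullback of the corresponding divisor on $M_T$.
* **(F3)** The ψ-classes are base point free. The differences $x_i-x_j$ are sections of $\psi_\infty$ and define Kapranov's morphism to $\mathbb P(k^J/\langle1\rangle)$. Those with $i,j\in I$, where $|I|\ge2$, generate $\psi_\infty(-\sum_{I\subset I'\ne J}\Delta_{I'})$. If $i,j\in I$ and $l\notin I$, the cross-ratio $(x_i-x_j)/(x_l-x_j)$ vanishes on $\Delta_I$.

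**Lemma 2.1.** *$D(f)$ is nef if and only if every $D_{\mathbf U}(f)$ is nonnegative on the interior curves of $M_{\mathbf U}$.*

*Proof.* Given a curve, apply (F2) to the smallest closed stratum containing it. ∎

**Lemma 2.2.** *Let $\pi:M_J\to Z$ be a morphism to a projective variety, $A$ the pullback of an ample class, and $D$ a divisor. Suppose that every irreducible closed $W\subset M_J$ meeting the interior satisfies one of the following:*

* *(a) $D$ is nonnegative on the interior curves in $W$;*
* *(b) $D$ is effective on a reduced irreducible component $\Gamma$ of the geometric generic fibre of $W\to\pi(W)$.*

*Then $D+cA$ is nonnegative on all interior curves for $c\gg0$. In particular, this holds for every $D$ if $\pi$ is quasi-finite on the interior.*

*Proof.* We prove the conclusion for curves in $W$ by Noetherian induction. Case (a) is clear.

In case (b), $\Gamma$ and a nonzero section of a multiple of $D$ are defined over a finite extension of $k(\pi(W))$. Let $Z'$ be the normalization of $\pi(W)$ in this extension. Let $W'$ be the closure of the model of $\Gamma$ in $W\times_{\pi(W)}Z'$. Then $W'\to W$ is finite and surjective.

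Since $A$ comes from an ample class on $Z'$, the section extends to a section of a multiple of $D+cA$ on $W'$ for some $c$. So every curve of $W$ on which $D+cA$ is negative lies in the image of the zero locus. This image is a proper closed subset, and induction applies. ∎

## 3. Hyperplanes over a finite field

Let $S=\mathbb F_q^d$, $N=|S|$, and $I^c=S\setminus I$. Fix a set $\Sigma\subset\mathbb P(S^*)(\mathbb F_q)$ of *directions*. The *blocks* of direction $a\in\Sigma$ are the $q$ level sets of the linear form $a$. Two blocks are either disjoint or share at least $N/q^2$ points.

**Lemma 3.1.** *Let $r$ be even, and suppose any $r$ directions are linearly independent. If $m\ge q$, then any $m$ blocks cover all but at most $C_rN(q/m)^{r/2}$ points, where $C_r$ depends only on $r$.*

*Proof.* For a random point, let $\xi_a\in\{0,1\}$ record whether it lies in a chosen block of direction $a$. These variables are $r$-wise independent, and their sum $\xi$ has mean $\mu=m/q\ge1$.

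Expand $E(\xi-\mu)^r$ in the centred variables. Only terms in which each index occurs at least twice survive, and $|E(\xi_a-E\xi_a)^j|\le E\xi_a$ for $j\ge2$. Hence $E(\xi-\mu)^r\le C_r\mu^{r/2}$, and so $\Pr(\xi=0)\le C_r\mu^{-r/2}$. ∎

The next proposition shows the mechanism in its simplest form. It is not needed later.

**Proposition 3.2.** *In characteristic $p$, the F-conjecture fails for $\overline M_{0,q^6+1}$ whenever $q$ is a large power of $p$.*

*Proof.* Let $S$ be the space of polynomials of degree at most $5$ over $\mathbb F_q$. Take as directions the evaluations at the points of $\mathbb F_q$; any six are independent. Let $m=\lfloor q^2/21\rfloor$. By Lemma 3.1, any $m$ blocks miss at most $v$ points, where $0<v=O(N/q^3)$. Put
$$h_{\mathcal T}(I)=\tfrac vm|\mathcal T|-\Big|\bigcup\mathcal T\setminus I\Big|,\qquad \tau(I)=4v-|I^c|,\qquad f=\max\Big(\tau,\max_{|\mathcal T|\le m}h_{\mathcal T}\Big),$$
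where $\mathcal T$ ranges over families of blocks, including the empty family. Then $f\ge0$, $f$ vanishes on singletons, $f(S)=4v$, and $f(B)\ge v/m$ for each block $B$.

The curve $C\subset M_S$ given by $t\mapsto(x(t))_{x\in S}$ is interior. It has $\psi_\infty\cdot C=5$ and meets $\Delta_B$ for all $q^2$ blocks. Thus $D(f)\cdot C\le20v-q^2v/m<0$.

It remains to show that $D(f)$ is F-nef. Writing unions by juxtaposition, this means that for disjoint $X,Y,Z$,
$$f(X)+f(Y)+f(Z)+f(XYZ)\ge f(XY)+f(XZ)+f(YZ).$$

Suppose $f=\tau$ at $XY$ and at $XZ$. Then $|Y|,|Z|\le4v$, so $f(YZ)=0$. Now use $\tau(X)+\tau(XYZ)=\tau(XY)+\tau(XZ)$.

Suppose $f=\tau$ at $XY$ only, so that $|Z|\le4v$. Take optimal families $\mathcal T,\mathcal T'$ for $XZ,YZ$. A block of $\mathcal T$ and a block of $\mathcal T'$ share at most $6v<N/q^2$ points, so they are disjoint. Hence $h_{\mathcal T}(X)+h_{\mathcal T'}(Y)\ge f(XZ)+f(YZ)-|Z|$. Now use $\tau(XYZ)=f(XY)+|Z|$.

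Otherwise take optimal families $\mathcal T_{XY},\mathcal T_{XZ},\mathcal T_{YZ}$. Let $\mathcal T_{XYZ}$ be their union, and put $\mathcal T_X=\mathcal T_{XY}\cap\mathcal T_{XZ}$, and similarly for $Y,Z$. If $\mathcal T_{XYZ}$ has more than $m$ blocks, then $h_{\mathcal T_{XYZ}}\le\tau$. So it suffices to prove the inequality with each $f(I)$ replaced by $h_{\mathcal T_I}(I)$.

A block of $\mathcal T_X$ has at most $2v$ points outside $X$. Hence $\bigcup\mathcal T_X,\bigcup\mathcal T_Y,\bigcup\mathcal T_Z$ are pairwise disjoint, and the two sides count equally many blocks. We compare the subtracted terms point by point.

* A point of $X$ is subtracted at most once on the left, and only if it lies in $\bigcup\mathcal T_{YZ}$. In that case it is subtracted on the right. The same holds for $Y$ and $Z$.
* A point outside $XYZ$ is subtracted at most twice on the left. If it is subtracted $i$ times, it lies in at least $i$ of the three unions on the right.

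This proves the inequality. ∎

## 4. The transfer theorem

From now on, $q=p^s$ with $s\ge2$, and $q$ exceeds a suitable absolute constant. Assume that $|\Sigma|\ge q^{3/2}$ and that any $42$ directions are linearly independent. Put $m=|\Sigma|+q$, and choose rational numbers $e$ and $w_a$ ($a\in\Sigma$) with
$$1\le w_a\le2,\qquad 240m/q\le e\le q. \tag{1}$$
In characteristic $p$, let $Y$ be the blow-up of $\mathbb P^{d-1}$ at $\Sigma$, and let $L=eH-\sum w_aE_a$.

For each collinear triple $T\subset S$ there is a forgetful map $M_S\to M_T=\mathbb P^1$. Let $A$ be the sum of the pullbacks of $\mathcal O(1)$ under these maps.

**Theorem 4.1.** *There is a class $D_L$ on $M_S$, defined independently of the ground field, with the following properties.*

1. *In characteristic $p$ there are a subvariety $X\subset M_S$ and a birational morphism $\rho:X\to Y$, both independent of $L$. They satisfy $A|_X=0$, and $D_L|_X$ is a positive multiple of $\rho^*L$.*
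2. *If $\operatorname{char}k=p$ and $L$ is nef, or if $\operatorname{char}k\ne p$, then $D_L+cA$ is nef for $c\gg0$.*

To define $D_L$, put
$$u=N/q^{10},\qquad K_0=5um,\qquad K=equ.$$
Then $48K_0\le K\le N/q^8$. By Lemma 3.1, **any $m$ blocks cover all but at most $u$ points.** Give a block $B$ of direction $a$ the weight $u_B=uw_a$. Define
$$h_{\mathcal T}(I)=\sum_{B\in\mathcal T}u_B-\Big|\bigcup\mathcal T\setminus I\Big|,\qquad f_{\mathcal T}=\max_{\mathcal T'\subset\mathcal T}h_{\mathcal T'},\qquad f_*=\max_{|\mathcal T|\le m}h_{\mathcal T},$$
$$f_0(I)=\max\big(K_0-|I^c|,\ f_*(I)\big),\qquad f(I)=\max\big(K-3|I^c|,\ f_*(I)\big).$$
We set $D_L=D(f)$.

We have $0\le f_*\le f_0\le f$ and $f_0\le K_0$. Say that $I$ *nearly contains* $B$ if $|B\setminus I|\le N/q^8$. If $|\mathcal T|\le m$ and $h_{\mathcal T}(I)\ge0$, then $I$ nearly contains each block of $\mathcal T$. If $K-3|I^c|>0$, then $I$ nearly contains every block. So $f(I)=0$ unless $I$ nearly contains a block.

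**Lemma 4.2.**

1. *Both $f_0$ and $f$ are supermodular: $F(I)+F(I')\le F(I\cup I')+F(I\cap I')$ for $F=f_0,f$.*
2. *If $|Z^c|\ge K_0$, there is a family $\mathcal T$ with $|\mathcal T|\le m$ such that $f_*=f_{\mathcal T}$ on all subsets of $Z$.*

*Proof.* Comparing the subtracted terms point by point gives
$$h_{\mathcal T}(I)+h_{\mathcal T'}(I')\le h_{\mathcal T\cup\mathcal T'}(I\cup I')+h_{\mathcal T\cap\mathcal T'}(I\cap I'). \tag{2}$$
The covering property gives
$$h_{\mathcal T}(I)\le4um+u-|I^c|\le K_0-|I^c|\qquad\text{if } m\le|\mathcal T|\le2m. \tag{3}$$

(1) If the maxima at $I$ and $I'$ are both attained by families, use (2) and (3). Suppose instead that the maximum at $I$ is attained by the linear term, of slope $\gamma\in\{1,3\}$. That term gains $\gamma|I'\setminus I|$ on passing to $I\cup I'$. No term loses more than this on passing from $I'$ to $I\cap I'$.

(2) Let $\mathcal T$ attain $f_*(Z)$, and let $\mathcal T'$ attain $f_*(I')$, where $I'\subset Z$. By optimality or by (3), $h_{\mathcal T\cup\mathcal T'}(Z)\le h_{\mathcal T}(Z)$. So (2) shows that $\mathcal T\cap\mathcal T'$ also attains $f_*(I')$. ∎

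Call a set function *1-Lipschitz* if adding a point increases it by an amount in $[0,1]$.

**Lemma 4.3.** *Let $|\mathcal T|\le m$ and let $\mathbf U$ be a tuple. There is a 1-Lipschitz quadratic function $Q\ge f_{\mathcal T}$ that equals $f_{\mathcal T}$ at $U$ and at each $U_i$.*

*Proof.* After splitting every point into the same number of copies and rescaling, we may assume that the $u_B$ are integers. Give each $B\in\mathcal T$ exactly $u_B$ *tokens*. There are at most $K$ tokens in all.

Say that $B$, and each of its tokens, has *home* $U_i$ if $|B\setminus U_i|\le2K$. Since $4K<N/q^2$, homes are unique, and blocks with different homes are disjoint. Form a bipartite graph by joining each token of $B$ to the points of $B$ outside its home, or to all of $B$ if it has no home.

Choose a maximum matching of tokens into $U^c$. By the deficiency form of Hall's theorem, it leaves exactly $f_{\mathcal T}(U)$ tokens unmatched. Enlarge it by augmenting paths to a maximum matching of the whole graph. Covered points stay covered.

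Tokens with different homes have disjoint neighbourhoods, and homeless tokens have more than $K$ neighbours. So all homeless tokens are matched, and for each $i$ as many tokens with home $U_i$ as possible are matched. By Hall's theorem again, at most $f_{\mathcal T}(U_i)$ of the latter are unmatched.

Now assign disjoint pairs of points to the tokens, each pair lying in the token's block.

* An unmatched token receives two points of its home.
* A matched token receives its matched point and a second point, chosen so that the pair does not lie in a single part.

There is room to choose these greedily. A block has more than $2K$ points in its home, and a homeless block has more than $2K$ points outside each part.

Let $Q(I)$ count the pairs contained in $I$. Since the pairs are disjoint, $Q$ is 1-Lipschitz and $Q\ge h_{\mathcal T'}$ for every $\mathcal T'\subset\mathcal T$. By construction, $Q(U)\le f_{\mathcal T}(U)$ and $Q(U_i)\le f_{\mathcal T}(U_i)$. ∎

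## 5. Rigidity of maps that preserve lines

Let $\Omega$ be a field. Given an embedding $\sigma:\mathbb F_q\to\Omega$, an additive map $\tau$ is *σ-linear* if $\tau(\lambda v)=\sigma(\lambda)\tau(v)$. A *σ-affine* map is a σ-linear map plus a constant. The first lemma is a form of the fundamental theorem of projective geometry.

**Lemma 5.1.** *Let $\varphi$ be an injection of $\mathbb F_q^2$ into a projective space over $\Omega$. Suppose that it maps lines into lines and that its image is not collinear. Then in suitable coordinates on a plane, $\varphi(a,b)=[1:\sigma(a):\sigma(b)]$ for a field embedding $\sigma$.*

*Proof.* The preimage of a linear subspace is closed under joining points by lines, so it is an affine subspace. Hence the image spans a plane, and each line of $\mathbb F_q^2$ is the full preimage of its image line.

Suppose three parallel lines map to the sides of a triangle. No point maps to a vertex. Menelaus' theorem then gives injections $\alpha,\beta,\gamma:\mathbb F_q\to\Omega^*$ with $\alpha(a)\beta(a')=\gamma(a+a')$. So $\alpha/\alpha(0)$ embeds $(\mathbb F_q,+)$ in $\Omega^*$. This is impossible, because $q$ is not prime and finite subgroups of $\Omega^*$ are cyclic.

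Thus the horizontal lines have concurrent images, and so do the vertical lines. The two centres are distinct, and the line joining them misses the image. Send this line to infinity. Then $\varphi(a,b)=(\alpha(a),\beta(b))$, and we may normalize $\alpha,\beta$ to fix $0$ and $1$.

The lines $b=\lambda a$ give $\beta(\lambda a)=\beta(\lambda)\alpha(a)$. So $\alpha=\beta=:\sigma$ is multiplicative. The line $b=a+1$ gives $\sigma(a+1)=1+c\sigma(a)$ for a constant $c$. Hence $\sigma(a+b)=\sigma(b)+c\sigma(a)$ for $b\ne0$, and symmetry in $a,b$ forces $c=1$. ∎

We also use the linearity test of Blum–Luby–Rubinfeld [BLR] in its standard form. *Let $\tau$ map a finite abelian group to an abelian group. If $\tau(v+w)=\tau(v)+\tau(w)$ fails for at most a fraction $\epsilon<1/6$ of pairs, then $\tau$ agrees with a homomorphism outside a fraction at most $2\epsilon$ of points.*

**Lemma 5.2.** *Let $U\subset S$ with $|U^c|\le N/q^8$, and let $V$ be an $\Omega$-vector space of dimension at least $3$. Let $\varphi:U\to\mathbb P(V)$ have spanning image, send collinear points to collinear points, and have fibres of size at most $N/q^8$. Call preimages of linear subspaces* flats. *Then one of the following holds.*

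* **(R1)** *There are $o\in U$ and $z\in S$ such that every block nearly contained in a flat avoiding $o$ passes through $z$.*
* **(R2)** *There are an embedding $\sigma:\mathbb F_q\to\Omega$ and a nowhere zero σ-affine map $\Theta:S\to V$ with $\varphi=[\Theta]$ on $U$. Any flat $I\ne U$ that nearly contains a block $B$ equals $B\cap U$.*

*Proof.* Call a line or plane *good* if it lies in $U$ and $\varphi$ is injective on it. By a union bound, a random line or plane fails to be good with probability at most $q^{-6}+\frac12q^{-4}\le q^{-4}$.

*Step 1: every flat is small or large.* Let a flat $I$ have density $\theta$ in $S$. If $a\notin I$, $b\in I$ and the line $ab$ is good, then $b$ is the only point of $I$ on that line. For fixed $a$ there are at most $N/(q-1)$ such points $b$. Hence
$$(1-\theta)\big(\theta-\tfrac1{q-1}\big)\le q^{-4}.$$
So $I$ is either *small*, meaning $\theta\le2/q$, or *large*, meaning $\theta\ge1-q^{-2}$. The intersection of two large flats is therefore large. Choose a point $o$ lying in all large flats.

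*Step 2: suppose some flat $I\ne U$ is large.* Choose $z\in U\setminus I$. On each line through $z$, the map $\varphi$ is constant on the points of $I$, since otherwise $z\in I$.

Suppose a flat $I'$ nearly contains a block $B$ with $z\notin B$. At least $N/2q$ points $b\in B$ lie in $I\cap I'$. For each of them, $I'$ contains all points of $I$ on the line $zb$. So $I'$ has density at least $(q-1)/2q-q^{-2}$. It is therefore large and contains $o$. This gives (R1).

*Step 3: suppose all flats other than $U$ are small.* Three random points span a good plane with noncollinear image with probability at least $1-3/q$. After translating $S$, we may assume that this remains true with the first point fixed at $0$. Choose a vector $\Theta_0$ representing $\varphi(0)$.

By Lemma 5.1, for every nonzero $v$ in such a plane through $0$ we can write
$$\varphi(\lambda v)=[\Theta_0+\sigma_v(\lambda)\tau(v)]\qquad(\lambda\in\mathbb F_q),$$
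with $\sigma_v$ an embedding and $\tau(v)\notin\Omega\Theta_0$.

The pair $(\sigma_v,\tau(v))$ is unique. Indeed, a second pair $(\sigma',\alpha\Theta_0+\beta\tau(v))$ satisfies $\sigma'(\mu)+\alpha=\beta\sigma_v(\mu)$ for all $\mu\ne0$. Additivity gives $\alpha=0$, and then $\mu=1$ gives $\beta=1$.

Define $\tau$ arbitrarily at the remaining points. For at least a fraction $1-3/q$ of pairs $(v,w)$, we have $\sigma_v=\sigma_w$ and $\tau(v+w)=\tau(v)+\tau(w)$. So a single $\sigma$ equals $\sigma_v$ outside a fraction $3/q$ of the $v$. Also $\tau$ agrees with an additive map $\tau'$ outside a fraction $6/q$.

For fixed $\lambda\ne0$, the additive maps $\tau'(\lambda v)$ and $\sigma(\lambda)\tau'(v)$ agree for more than half of all $v$, hence for all $v$. Thus $\Theta=\Theta_0+\tau'$ is σ-affine. The set $G\subset U$ on which $\Theta\ne0$ and $\varphi=[\Theta]$ has density at least $1-9/q$.

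We claim that $G$ contains every $x\in U$ with $\Theta(x)\ne0$. Otherwise $\varphi(x)$ and $[\Theta(x)]$ span a line $R$. Consider a line through $x$ that contains two points of $G$. On it, $[\Theta]$ is either constant where defined, or injective. In the first case its points in $G$ map to $[\Theta(x)]$. In the second, their images span a line containing both $\varphi(x)$ and $[\Theta(x)]$. So $\varphi^{-1}(R)$ contains all but at most $N/(q-1)$ points of $G$. This contradicts smallness and proves the claim.

Finally, let a flat $I\ne U$ nearly contain $B$, and let $y\in V^*$ be any nonzero form vanishing on $\varphi(I)$. The zero set of $y\circ\Theta$ is an affine subspace containing $I$. It is not all of $S$, since $G$ is not contained in a small flat. Hence it equals $B$. If $\Theta(z)=0$ for some $z\in S$, then $z\in B$, and (R1) holds. Otherwise (R2) holds. ∎

## 6. Proof of Theorem 4.1

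We prove part 2 first. Fix a tuple $\mathbf U$ in $S$, and put $t=|U^c|$ and $D=D_{\mathbf U}(f)$. The restriction of $A$ to $M_{\mathbf U}$ is the pullback of an ample class under the morphism $\pi$ that records the ratios
$$(x_i-x_j)/(x_l-x_j)$$
for all collinear $i,j,l\in U$ lying in three different parts. By Lemma 2.1, it suffices to verify the hypothesis of Lemma 2.2.

Take $W$ and $\Gamma$ as in that lemma, with $\Gamma$ defined over the algebraic closure $\Omega$ of $k(\pi(W))$. Regard the interior points of $\Gamma$ as functions $U\to\Omega$ that are constant on parts. Let $\Lambda$ be the span of these functions and the constants.

Evaluation defines $\varphi:U\to\mathbb P(\Lambda^*)$, whose fibres are the parts. The ratios above are constant on $\Gamma$, so $\varphi$ sends collinear points to collinear points. If $\dim\Lambda=2$, then $\Gamma$ is a point and there is nothing to prove. Assume $\dim\Lambda\ge3$, and define flats as in Lemma 5.2.

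**A criterion for effectivity.** Suppose a union of parts $I$ is not a flat. Then on $\Gamma$ there is a relation $x_l-x_j=\sum_{i\in I}c_i(x_i-x_j)$ with $j\in I$ and $l\notin I$. By (F3), $\Delta_I$ is disjoint from $\Gamma$.

If $Q$ is quadratic as a function of sets of parts, then $D=\sum(Q-f)(I)\Delta_I$ by (F1). So $D|_\Gamma$ is effective if there is such a $Q$ with
$$Q\ge f\text{ on all flats other than the parts},\qquad Q\le f\text{ at }U\text{ and at each part}. \tag{4}$$

We use two devices to build $Q$.

*Stars.* Let $F$ be $f$ or $f_0$. Add the points of $U\setminus U_1$ to $U_1$ one at a time, and let $\beta_i$ be the increase of $F$ when $i$ is added. Put
$$Q^F(I)=\mathbf 1[U_1\subset I]\Big(F(U_1)+\sum_{i\in I\setminus U_1}\beta_i\Big).$$
This is quadratic in the parts and equals $F$ at $U_1$ and $U$. By supermodularity, $Q^F\ge F$ on sets containing $U_1$. For $F=f_0$ we have $0\le\beta_i\le1$.

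*Padding.* Suppose $|U\setminus U_i|\ge2K$ for all $i$. A maximal collection of disjoint pairs in $U$, each joining different parts, has at least $K$ members. By scaling its counting function, we obtain a 1-Lipschitz quadratic function that vanishes on the parts and takes any prescribed value in $[0,K]$ at $U$.

**Case 1: some part, say $U_1$, has $|U_1^c|<N/2q$.** Then $f$ vanishes on sets disjoint from $U_1$, so $Q^f$ satisfies (4).

Assume from now on that Case 1 does not hold. Padding is then available whenever $t\le K$.

**Case 2: $t\ge K_0$.** Lemmas 4.2(2) and 4.3 give a 1-Lipschitz quadratic function that dominates $f_*$ on subsets of $U$, with equality at $U$ and at the parts. If $f(U)>f_*(U)$, then $t<K$, and we add padding to reach the value $f(U)$ at $U$. The resulting $Q$ satisfies
$$Q(I)\ge f(U)-2|U\setminus I|\ge K-3|I^c|.$$
So (4) holds.

Assume from now on that $t<K_0$. Then $f(U)=K-3t\ge2K_0$.

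**Case 3: there are a part $U_1$ and a family $\mathcal T$ with $|\mathcal T|\le m$ such that $f=f_{\mathcal T}$ on all flats disjoint from $U_1$.** Apply Lemma 4.3 to $\mathcal T$ and $(U_2,\dots,U_j)$, obtaining $Q_1$. The function $Q_1(I\setminus U_1)+Q^{f_0}(I)$ is at most $2K_0$ at $U$. Add padding to obtain $Q$ with $Q(U)=f(U)$.

Then $Q\le f$ on the parts, and $Q\ge f$ on flats disjoint from $U_1$. If $I\supset U_1$, then $Q(I)\ge f_0(I)\ge f_*(I)$, and also $Q(I)\ge f(U)-3|U\setminus I|=K-3|I^c|$. So (4) holds.

If some part has at least $K$ points, Case 3 applies, by Lemma 4.2(2) for the complement of that part. Otherwise Lemma 5.2 applies. In situation (R1), Case 3 applies again: take $U_1$ to be the part containing $o$, and $\mathcal T$ to be the $|\Sigma|$ blocks through $z$.

Only (R2) remains. It forces $\operatorname{char}k=p$, so part 2 is already proved in all other characteristics.

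**The situation (R2).** Composition with $\Theta$ identifies $\Lambda$ with a space of σ-affine functions on $S$. Let $\ell_0$ correspond to $1\in\Lambda$, so that configurations have the form $\ell/\ell_0$. Let $\ell_a$ and $\ell_B$ be obtained by applying $\sigma$ to the form $a$ and to an equation of $B$.

Kapranov's morphism restricts to a map $\Gamma\to\mathbb P(\Lambda/\langle\ell_0\rangle)$ whose image lies in no hyperplane. Call $B$ *visible* if $B\cap U$ is a flat; then $\ell_B\in\Lambda$. By (R2),
$$D|_\Gamma=(K-3t)\psi_\infty-\sum_{B\text{ visible}}\max(0,\,u_B-|B\setminus U|)\,\Delta_{B\cap U}. \tag{5}$$
For visible $B$, the differences $x_i-x_j$ with $i,j\in B\cap U$ cut out the point $P_B=[\ell_B]$. By (F3), the divisor $\Delta_{B\cap U}|_\Gamma$ is the scheme-theoretic preimage of $P_B$.

**Case 4: $\ell_0$ is not constant.** We divide the visible blocks into at most $m$ groups, so that the points $P_B$ in each group are distinct and lie in a hyperplane.

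* If $\dim\Lambda=3$, at most three directions have visible blocks. Use at most $3q$ singleton groups.
* If $\dim\Lambda\ge4$, use one group for each direction $a$ with $\ell_0\notin\langle1,\ell_a\rangle$. The points in such a group are distinct and collinear. At most one direction remains, and for it we use at most $q$ singleton groups.

Hence $m\psi_\infty-\sum_{B\text{ visible}}\Delta_{B\cap U}$ is effective on $\Gamma$. Since $u_B\le2u$ and $K-3t\ge2um$, the class (5) is effective.

**Case 5: $\ell_0$ is constant.** The coordinates of $\pi$ on $\Gamma$ now lie in $\sigma(\mathbb F_q)$. So $\pi(W)$ is a point and $\Gamma=W$. We verify condition (a) of Lemma 2.2.

Taking linear parts maps $W$ to $\mathbb P^{d-1}$, and sends $P_B$ to $[\ell_a]$ when $B$ has direction $a$. Let $C\subset W$ be an interior curve, and put $\delta=\psi_\infty\cdot C$. Let $\mu_a\le\delta$ be the degree of the preimage of $[\ell_a]$ on the normalization of $C$. The points $[\ell_a]$ form a Galois conjugate of $\Sigma$, so nefness of $L$ gives $\sum w_a\mu_a\le e\delta$.

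Put $b_a=\sum_B\min(u_B,|B\setminus U|)$, summed over the blocks of direction $a$. By (5),
$$D\cdot C\ \ge\ qu\Big(e\delta-\sum w_a\mu_a\Big)+\sum b_a\mu_a-3t\delta. \tag{6}$$
If $\sum w_a\mu_a\le e\delta/2$, the right side is at least $(K/2-3t)\delta\ge0$. So we may assume $\sum\mu_a\ge e\delta/4$.

Call $a$ *bad* if $b_a<24t/e$. We claim that there are fewer than $r=\lceil2m/q\rceil\le e/80$ bad directions.

A bad direction has at most $b_a/u<120m/e\le q/2$ blocks with $|B\setminus U|\ge u_B$. Its other blocks, at least $q/2$ in number, contain at most $b_a$ points of $U^c$ in total. If there were $r$ bad directions, these other blocks would number at least $m$, and so would cover all but $u$ points of $S$. Then $t\le u+24rt/e\le u+0.3t$, so $t\le2u$. But then every direction has $b_a\ge\min(t,u)\ge t/2\ge24t/e$, a contradiction. This proves the claim.

The directions that are not bad therefore have $\sum\mu_a\ge e\delta/8$. Thus $\sum b_a\mu_a\ge3t\delta$, and (6) gives $D\cdot C\ge0$. This proves part 2.

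**Proof of part 1.** Let $X\subset M_S$ be the closure of the locus of injective $\mathbb F_q$-linear maps $S\to k$. All ratios of collinear triples are constant on $X$, so $A|_X=0$.

The flats for $X$ are the affine subspaces of $S$. Among these, $f$ is nonzero only at $S$ and at the blocks. Kapranov's morphism maps $X$ birationally onto $\mathbb P^{d-1}$. As above, the preimage of $a\in\Sigma$ is the Cartier divisor $\Delta_B|_X$, for each of the $q$ blocks $B$ of direction $a$. So the morphism lifts to $\rho:X\to Y$, and
$$D_L|_X=\rho^*\Big(KH-\sum quw_aE_a\Big)=qu\,\rho^*L.\qquad∎$$

## 7. The examples in genus zero

Let $P=\mathbb P^1\times\mathbb P^1$, with an ample line bundle $h$. Let $Y_0$ be the blow-up of $P$ at a nonempty finite set $\Sigma_0$ of $\overline{\mathbb F}_p$-points. Choose coordinates and a power $q_0>20000|\Sigma_0|$ of $p$ such that $\Sigma_0\subset(\mathbb F_{q_0}^*)^2$.

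Let $q$ be a large power of $q_0$, and put $R=(q-1)/(q_0-1)$. Let $\nu:P\to P$ raise both coordinates to the power $R$. This map is étale over the torus, and $x\mapsto x^R$ is the norm map $\mathbb F_q^*\to\mathbb F_{q_0}^*$. So $\Sigma=\nu^{-1}(\Sigma_0)$ consists of $R^2|\Sigma_0|$ points, all rational over $\mathbb F_q$.

Embed $P$ in $\mathbb P^{d-1}$ by $|41h|$. Any $42$ points of $P$ become linearly independent, and $P$ is cut out by quadrics. To a class $L_0=e_0h-\sum w_iE_i$ on $Y_0$, associate the class
$$L=\frac{Re_0}{41}H-\sum_{a\in\Sigma}w_{\nu(a)}E_a$$
on $Y$. Say that $L_0$ lies in the *box* if $e_0$ and all the $w_i$ lie in $[1,2]$. For $q$ large, the hypotheses of Section 4 hold for every rational $L_0$ in the box.

The strict transform $Y'\subset Y$ of $P$ is a finite cover of $Y_0$, and $L|_{Y'}$ is the pullback of $L_0$. Nefness and semiampleness descend along surjections onto normal projective varieties. So if $\rho^*L$ is nef or semiample, then so is $L_0$.

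Conversely, if $L_0$ is nef and lies in the box, then $L$ is nef. Only curves outside $Y'$ and the exceptional divisors need checking. For such a curve of degree $\delta$, a quadric containing $P$ but not the curve gives $\sum E_a\cdot C\le2\delta$. Hence $L\cdot C\ge(e-4)\delta\ge0$.

**A nef divisor that is not semiample.** For every $p$, Totaro [To, §6] constructs twelve points of $P$ over $\overline{\mathbb F}_p$, lying on a smooth curve of bidegree $(2,3)$, such that the strict transform of that curve in the blow-up is nef and not semiample.

Take $h=\mathcal O(2,3)$ and $L_0=h-\sum E_i$. By Theorem 4.1, $D_L+cA$ is nef for $c\gg0$. Its restriction to $X$ is a positive multiple of $\rho^*L$, so it is not semiample.

**A nef cone that is not polyhedral.** Take $h=\mathcal O(2,2)$. The reducible or nonreduced curves have codimension two in $|h|$. So there is a pencil over $\overline{\mathbb F}_p$ with eight distinct base points and all members integral. Let $\Sigma_0$ be its base locus. Let $F=h-\sum E_i$ be the fibre class, and put $G=E_1-E_2$.

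Suppose the nef cone of $M_S$ is polyhedral. Let $\mathcal R$ be the cone of real classes $L_0$ in the span of $h$ and the $E_i$ for which $\rho^*L$ is numerically the restriction of a nef class on $M_S$. Then $\mathcal R$ is polyhedral, and it consists of nef classes. By Theorem 4.1, it contains every rational nef class in the box.

For rational $\eta>0$, the class $G+\eta h$ is relatively ample for the fibration. Hence $\frac32F+\epsilon(G+\eta h)\in\mathcal R$ for small rational $\epsilon>0$. The cone of feasible directions at a point of a polyhedral cone is closed. Therefore $\frac32F+\epsilon G\in\mathcal R$ for some $\epsilon>0$. This class has self-intersection $-2\epsilon^2$, so it is not nef, a contradiction.

**Dependence on the characteristic.** On the same surface take $L_0=h-2\sum E_i$, which has negative self-intersection. By Theorem 4.1, $D_L+cA$ is nef in characteristic zero for $c\gg0$. In characteristic $p$ it is not nef for any $c$.

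## 8. Passage to all large $g+n$

Fedorchuk and Mellit [FM] proved that every F-nef divisor is a pullback of a symmetric F-nef divisor. We need the analogous statement for nef divisors, and we use their idea of encoding subsets by residues modulo distinct primes.

**Proposition 8.1.** *Fix $r\ge3$. For all large $n$ there is a morphism $\alpha:\overline M_{0,r+1}\to\overline M_{0,n}$, defined over $\mathbb Z$, such that over any algebraically closed field every nef divisor on $\overline M_{0,r+1}$ is the pullback of an $S_n$-invariant nef divisor.*

*Proof.* Let $D(f)$ be nef on $M_J$, where $J=\{1,\dots,r\}$. Choose distinct primes $p_1,\dots,p_r$, and put $v_i=\prod_{j\ne i}p_j$ and $R=\sum v_i$. For $x\in\mathbb Z/p_1\cdots p_r$, let $\operatorname{supp}x=\{i:p_i\nmid x\}$, and define
$$F(x)=f(\operatorname{supp}x)+c\sum_{i\le i'}\mathbf 1\big[\operatorname{supp}x\cap\{i,i'\}\ne\emptyset\big].$$
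Residues $a_0,\dots,a_j$ with sum zero define a divisor $D(F;a)$ on $\overline M_{0,j+1}$, by the function $I\mapsto F(\sum_{s\in I}a_s)$. Since $F$ is even, any marking may serve as $\infty$.

*Step 1: for fixed $a$ and $c\gg0$, the divisor $D(F;a)$ is nonnegative on interior curves.* By (F2), we may delete the markings with $a_s=0$. We may assume that at least four markings remain. Put $E_i=\{s:p_i\nmid a_s\}$. These sets cover the markings, and none is a singleton.

The term indexed by $(i,i')$ is pulled back from $\overline M_{0,E_i\cup E_{i'}}$. There it equals the ample class $\sum\psi_s-\Delta$, where $\Delta$ is the total boundary, plus an effective boundary divisor. It is zero if $|E_i\cup E_{i'}|\le3$.

Suppose all nonempty $E_i$ are pairs containing a common marking. Take that marking as $\infty$. The other $a_s$ have disjoint supports, so the term involving $f$ has the form $D_{\mathbf U}(f)$, which is nef.

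In all other cases we show that the map to $\prod\overline M_{0,E_i\cup E_{i'}}$ is quasi-finite on the interior, so that Lemma 2.2 applies. This is clear if some $|E_i|\ge3$. Otherwise, as there are at least four markings, two of the pairs are disjoint, say $E_1$ and $E_2$. In a fibre we may fix the positions of these four points.

Any other marking $s$ belongs to a pair $E_i=\{s,s'\}$. If $s'\in E_1\cup E_2$, a cross-ratio determines $x_s$. If not, then $x_{s'}=\gamma_1(x_s)=\gamma_2(x_s)$, where $\gamma_l$ is a prescribed nontrivial Möbius transformation fixing the points of $E_l$. Since $\gamma_1\ne\gamma_2$, there are finitely many solutions. This completes Step 1.

Fix $c$ large enough for the finitely many $a$ in which $a_1,\dots,a_j$ are positive integers with sum at most $R$.

*Step 2.* Let $n>2R$. Let $D'$ be the symmetric divisor on $\overline M_{0,n}$ given by $I\mapsto F(\min(|I|,n-|I|))$. Let $A'$ be an $S_n$-invariant pullback of an ample class from Hassett's moduli space with all weights $1/R$ [Ha].

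Consider a factor of a stratum whose branches carry $a_0,\dots,a_j$ markings. If some $a_s\ge n-R$, then $D'$ restricts to one of the divisors treated in Step 1. Otherwise $\sum\min(1,a_s/R)>2$. The corresponding component then survives Hassett's reduction, so the reduction is injective on the interior of this factor. By Lemmas 2.1 and 2.2, $D'+c'A'$ is nef for $c'\gg0$.

Let $\alpha$ attach fixed maximally degenerate curves with $v_i$ markings at $i$ and with $n-R$ markings at $\infty$. The reduction contracts the tail carrying the first $R$ markings, so $\alpha^*A'=0$. We have $\operatorname{supp}(\sum_{i\in I}v_i)=I$, and each function $\mathbf 1[I\cap\{i,i'\}\ne\emptyset]$ is quadratic. So $\alpha^*D'=D(f)$. ∎

**Proof of Theorem 1.** By [GKM, Theorem 0.7], in characteristic $\ne2$ every nef divisor on $\overline M_{0,g+n}/S_g$ is the pullback of a nef divisor on $\overline M_{g,n}$, under the map attaching $g$ nodal elliptic tails. This is not needed when $g=0$.

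Combine this with Proposition 8.1. For each space $M_S$ of Section 7 and all large $g+n$, we obtain a morphism $M_S\to\overline M_{g,n}$ under which every nef divisor on $M_S$ is the pullback of a nef divisor.

1. A nef extension of a non-semiample nef divisor is not semiample.
2. If the nef cone of $\overline M_{g,n}$ were polyhedral, its image would be a closed polyhedral subcone of the nef cone of $M_S$ containing all rational nef classes. It would then be the whole nef cone of $M_S$, contrary to Section 7.
3. Extend the last divisor of Section 7 to a nef divisor on $\overline M_{g,n}$ in characteristic zero. The same combination of tautological classes is not nef in characteristic $p$, because its pullback to $M_S$ is not nef. Now add a small class that is ample in characteristic zero. ∎

## References

* [BH] M.-F. Balcan, N. Harvey, *Submodular functions: learnability, structure, and optimization*, SIAM J. Comput. 47 (2018).
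* [BLR] M. Blum, M. Luby, R. Rubinfeld, *Self-testing/correcting with applications to numerical problems*, J. Comput. System Sci. 47 (1993).
* [Br] L. Braun, *The moduli space of stable rational curves with seven marked points is not a Mori Dream Space*, arXiv:2611.41144.
* [Ch1] D. Choi, *Conformal block divisors for discrete series Virasoro VOA* $\mathrm{Vir}_{2k+1,2}$, arXiv preprint, February 2025.
* [Ch2] D. Choi, *Extremal effective curves and non-semiample line bundles on* $\overline M_{g,n}$, arXiv:2511.02019.
* [CT1] A.-M. Castravet, J. Tevelev, *Rigid curves on* $\overline M_{0,n}$ *and arithmetic breaks*, Contemp. Math. 564 (2012).
* [CT2] A.-M. Castravet, J. Tevelev, $\overline M_{0,n}$ *is not a Mori dream space*, Duke Math. J. 164 (2015).
* [Fe] M. Fedorchuk, *Semiampleness criteria for divisors on* $\overline M_{0,n}$, arXiv:1407.7839.
* [FM] M. Fedorchuk, A. Mellit, *Symmetric and non-symmetric F-conjectures are equivalent*, arXiv:2507.12434.
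* [GKM] A. Gibney, S. Keel, I. Morrison, *Towards the ample cone of* $\overline M_{g,n}$, J. Amer. Math. Soc. 15 (2002).
* [Ha] B. Hassett, *Moduli spaces of weighted pointed stable curves*, Adv. Math. 173 (2003).
* [Ka] M. Kapranov, *Veronese curves and Grothendieck–Knudsen moduli space* $\overline M_{0,n}$, J. Algebraic Geom. 2 (1993).
* [Ke1] S. Keel, *Basepoint freeness for nef and big line bundles in positive characteristic*, Ann. of Math. 149 (1999).
* [Ke2] S. Keel, *Polarized pushouts for finite fields*, arXiv:math/0204243.
* [To] B. Totaro, *Moving codimension-one subvarieties over finite fields*, Amer. J. Math. 131 (2009), arXiv:0712.2049.
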